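\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\na}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\bg}{{\bar g}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\vH}{\mathbf{H}}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Positivity of quasi-local mass with a supersymmetric reference}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Liu--Yau quasi-local mass of spin initial data remains nonnegative, in every dimension, when the Euclidean reference is replaced by a convex domain in any manifold with a parallel spinor, such as a compact Calabi--Yau manifold. It suffices that the largest principal curvature of the boundary is positive and at most three times the sum of the others. The mass vanishes only for spacelike graphs over the reference domain. The proof rests on a sharp upper bound for the first Dirac eigenvalue in the conformal class of the boundary. It uses neither an asymptotically flat extension nor the positive mass theorem, and it covers all strictly convex Euclidean references. This answers a question of Schoen.
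\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In this paper, spacetimes are time oriented Lorentzian manifolds of dimension $n+2\geq 4$. The masses of Brown--York \cite{BY} and Liu--Yau \cite{LY} are attached to a boundary component $\Si^n$ of a compact spacelike hypersurface. Each is a difference of two boundary integrals, one taken in the given spacetime and one in a ground state with the same boundary metric. Such a difference is useful as a mass if it has the following properties.
\begin{enumerate}
\item It is nonnegative under the dominant energy condition.
\item It vanishes only for regions of the ground state.
\item The ground state is determined by the boundary.
\end{enumerate}

For $n=2$ and $\Si$ of positive Gauss curvature, the ground state is a convex body in $\bR^3$. Property (3) is then Cohn-Vossen's theorem. Liu and Yau \cite{LY} proved (1) and (2), building on the work of Shi and Tam \cite{ST}. For Euclidean references in higher dimensions, see \cite{ST,EMW,Ch1}.

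These proofs follow the reference out to infinity and apply a positive mass argument there, which leaves two problems. The first was posed by Schoen: to prove positivity from the compact region and its boundary alone. Mondal and Yau \cite{MY} recently did so for a class of nearly flat data, and recorded the general case as open. The second concerns other ground states. In higher dimensions every Riemannian manifold $M$ with a parallel spinor gives a supersymmetric vacuum $\bR\times M$. Calabi--Yau, hyperk\"ahler, $G_2$ and $\mathrm{Spin}(7)$ manifolds are examples. If $M$ is compact, there is no infinity to which a reference domain could be followed.

We solve the first problem. For the second, we prove (1)--(3) for convex domains in all such $M$ under a pinching condition, which excludes only boundary points where one principal curvature dominates all the others. We do not know whether that condition can always be dropped. In $3+1$ dimensions our theorem is that of Liu and Yau, and what is new is the proof. In higher dimensions the existence of a reference domain is a restriction on $\Si$, as it is in \cite{ST}.

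Section \ref{sec:def} contains the definition, examples and the main theorem. Section \ref{sec:riem} reviews the Riemannian case and states the eigenvalue inequality on which the theorem depends. The proofs are in Section \ref{sec:proof}.

\section{Definition of the mass and its properties}\label{sec:def}

Shape operators and mean curvatures are taken with respect to the outward normal, so the boundary of the unit ball in $\bR^{n+1}$ has mean curvature $n$.

A manifold with a nonzero parallel spinor is Ricci-flat. Consider a hypersurface in it with shape operator $A_0$, principal curvatures $\ka_1\leq\dots\leq\ka_n$ and mean curvature $H_0$. Its scalar curvature is
\[
R=H_0^2-|A_0|^2=2\sum_{i<j}\ka_i\ka_j .
\]
We call the hypersurface \emph{pinched} if, at every point,
\begin{equation}\label{eq:pinch}
\ka_1\geq 0,\qquad 2\ka_n<H_0+\sqrt{\tfrac{n}{n-1}R}.
\end{equation}
This forces $\ka_{n-1}>0$, so that $R>0$ and $\ka_n<H_0$. A convex hypersurface is pinched if
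\[
0<\ka_n\leq 3s,\qquad s=\ka_1+\dots+\ka_{n-1},
\]
because then $\ka_n-s<\sqrt{2\ka_ns}\leq\sqrt R$.

\begin{df}\label{df:ref}
A \emph{reference domain} is a compact connected Riemannian spin manifold $(M_0^{n+1},g_0)$, with connected boundary and a nonzero parallel spinor, that satisfies one of the following conditions.
\begin{enumerate}
\item[(a)] $\pa M_0$ is pinched.
\item[(b)] $M_0$ lies inside a domain $M_1$ of type (a), and the region between $\pa M_0$ and $\pa M_1$ is a product $\pa M_0\times[0,1]$ whose leaves have $H_0>0$ and $R>0$.
\end{enumerate}
\end{df}

In case (a) nothing is assumed outside $M_0$. Here are some examples.

\smallskip
\noindent\emph{Euclidean domains.} A smooth strictly convex body in $\bR^{n+1}$ is a reference domain, since its distant parallel hypersurfaces are pinched. The same argument applies to its product with a closed manifold carrying a parallel spinor. These products are the backgrounds of Dai's positive mass theorem \cite{Da}.

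\smallskip
\noindent\emph{Domains in compact manifolds.} Small geodesic balls are pinched, but a reference domain need not be nearly flat. The distance tubes about the central sphere of the Eguchi--Hanson space are strictly convex, and the large ones are pinched. These conditions are open. They therefore persist in the Ricci-flat K3 surfaces near the Kummer orbifold limit, which contain approximate rescaled copies of these tubes \cite{Do}. By analyticity, a domain in a K3 surface is not isometric to a domain in any complete noncompact Ricci-flat manifold.

\smallskip
Now let $\Om^{n+1}$ be a compact connected spacelike hypersurface with metric $g$, scalar curvature $R_g$ and second fundamental form $k$. The dominant energy condition is
\begin{equation}\label{eq:dec}
\mu\geq|J|,\qquad \mu=\tfrac12\big(R_g-|k|^2+(\tr k)^2\big),\qquad J=\di k-d\tr k .
\end{equation}
Let $H$ be the mean curvature of $\pa\Om$ in $\Om$, and let $P$ be the trace of $k$ over $\pa\Om$. We assume that $H>|P|$. The mean curvature vector is then spacelike, of length $|\vH|=\sqrt{H^2-P^2}$. If a component $\Si$ of $\pa\Om$ is identified isometrically with the boundary of a reference domain, we set
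\[
E(\Si)=\frac1{8\pi G}\int_\Si\big(H_0-|\vH|\big).
\]

\begin{thm}[positivity of the mass]\label{thm:main}
Let $(\Om,g,k)$ be spin, of dimension $n+1\geq3$. Assume \eqref{eq:dec}, and assume $H>|P|$ on $\pa\Om$. Let $\Si$ be a component of $\pa\Om$ that is identified with the boundary of a reference domain $M_0$ by an isometry preserving the induced spin structures. Then $E(\Si)\geq0$.

Equality holds if and only if $\pa\Om=\Si$ and the identification extends to an isometric embedding of $\Om$ into $(\bR\times M_0,-dt^2+g_0)$, with second fundamental form $k$, onto the graph of a function that vanishes on $\pa M_0$.
\end{thm}

For $n=2$, Weyl's theorem provides a reference domain whenever $\Si$ has positive Gauss curvature. The spin hypotheses then hold automatically, after passing to the orientation cover if necessary.

Property (3) is a consequence of the theorem. It is a version of Cohn-Vossen's theorem for special holonomy.

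\begin{cor}
An isometry between the boundaries of two reference domains that preserves the spin structures extends to an isometry of the domains.
\end{cor}

\begin{proof}
Use each domain as the reference for the other, with $k=0$. The two masses are nonnegative and their sum is zero, so both vanish. The function in Theorem \ref{thm:main} then has zero Hessian and zero boundary values, so it is zero.
\end{proof}

Neither the parallel spinor nor the matching of spin structures can be omitted. To see this, take the part $D^2\times S^2$ of the Riemannian Schwarzschild space of mass $m$ in which the area radius is at most $r$. Its boundary $S^1\times S^2$ has mean curvature
\[
\frac{2r-3m}{r^2\sqrt{1-2m/r}},
\]
and is umbilic when $r=3m$. The same boundary has the flat filling $S^1\times B^3$, with mean curvature $2/r$.

For $r=3m$ the flat filling has the larger mean curvature, and it carries both spin structures. So the theorem fails for a pinched reference that is only Ricci-flat. For $r<9m/4$ the Schwarzschild filling has the larger mean curvature. So the theorem fails for the flat reference if the spin structures are not matched.

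\section{The Riemannian case}\label{sec:riem}

When $k=0$, the hypotheses become $R_g\geq0$ and $H>0$, and the conclusion is
\begin{equation}\label{eq:st}
\int_\Si H\leq\int_\Si H_0 .
\end{equation}
Shi and Tam \cite{ST} proved \eqref{eq:st} for strictly convex $M_0\subset\bR^{n+1}$. They deform the exterior of $M_0$ by a parabolic equation, along which $\int(H_0-H)$ decreases to a multiple of the ADM mass. Eichmair, Miao and Wang \cite{EMW} extended this to other foliations of the exterior.

Spinors on the compact manifold $\Om$ have so far given weaker inequalities. For a reference with a parallel spinor, Hijazi and Montiel \cite{HM} proved $\int H\leq\int H_0^2/H$. This follows from \eqref{eq:st} by the Cauchy--Schwarz inequality, but gives no upper bound for $\int H$. Such upper bounds are given in \cite{Ba2,FHH,Ch2}. In our setting the bound of \cite{Ch2} gives
\[
\int_\Si H+|\Si|\min H\leq2|\Si|^{1/2}\|H_0\|_{L^2}.
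\]
The least upper bound for $\int H$ is used as a reference term in \cite{MM,FHH}. Theorem \ref{thm:main} computes it, among compatible spin fillings, for the boundary of any reference domain.

We now describe the spectral result behind the inequality of \cite{HM}. Let $\bS$ be the restriction to $(\Si,\gamma)$ of the spinor bundle of a manifold that it bounds. Let $\nu$ be the outward normal, $A$ the shape operator and $\bar\na$ the ambient connection. Set
\begin{equation}\label{eq:gauss}
c(Y)=\nu\cdot Y\cdot\,,\qquad \na_Y=\bar\na_Y-\tfrac12c(AY),\qquad D=\sum_ic(e_i)\na_{e_i},\qquad \omega=i\nu\cdot\,.
\end{equation}
Then $(\bS,c,\na)$ consists of one or two copies of the spinor bundle of $\Si$, and $\omega$ is a parallel self-adjoint involution that anticommutes with $D$. All of these depend only on $\gamma$ and the spin structure of $\Si$. We write $\Pi_\pm=\frac12(1\pm\omega)$.

For a smooth function $h>0$ on $\Si$, the operator $h^{-1}D$ is self-adjoint on $L^2(h\,d\sigma)$, and its spectrum is discrete and symmetric. Let $\la(h)$ be its least nonnegative eigenvalue, so that
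\begin{equation}\label{eq:ray}
\la(h)^2=\inf_{\psi\neq0}\frac{\int_\Si h^{-1}|D\psi|^2}{\int_\Si h|\psi|^2}.
\end{equation}
This is the first Dirac eigenvalue of the metric $h^2\gamma$.

\begin{thm}[\cite{HM}]\label{thm:hm}
If $\Si$ bounds a compact spin manifold with $R_g\geq0$ and $H>0$, then $\la(H/2)\geq1$.
\end{thm}

On the boundary of a reference domain we put $h_0=H_0/2$. A unit parallel spinor restricts to a section $\phi$ of $\bS$ with
\begin{equation}\label{eq:killing}
|\phi|=1,\qquad \na_Y\phi=-\tfrac12c(A_0Y)\phi,\qquad D\phi=h_0\phi .
\end{equation}
Together with Theorem \ref{thm:hm}, this gives $\la(h_0)=1$.

Our main step shows that the conclusion of Theorem \ref{thm:hm} already implies \eqref{eq:st}. The statement does not involve $\Om$.

\begin{thm}\label{thm:spec}
Let $\Si$ be the boundary of a reference domain. For every smooth $h>0$,
\[
\la(h)\int_\Si h\leq\frac12\int_\Si H_0 .
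\]
Equality holds if and only if $h$ is a constant multiple of $H_0$.
\end{thm}

In particular, the reference term $\int H_0$ is the maximum of $2\la(h)\int h$, which is an intrinsic invariant of the spin manifold $(\Si,\gamma)$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Outline of proof}

The first step is the inequality $\la(|\vH|/2)\geq1$. It is due to Hijazi, Montiel and Raulot \cite{HMR} for three-dimensional data without apparent horizons, and to Chow \cite{Ch2} in all dimensions when $\pa\Om$ is connected. We need it for each component of $\pa\Om$, together with the remainder terms. We therefore prove it in Sections \ref{sec:jang} and \ref{sec:dirac}, by the method of \cite{Ch1,Ch2}.

The new part is Theorem \ref{thm:spec}. Suppose that $\la(h)\geq1$ and $\int h=\int h_0$. Since also $\la(h_0)=1$, a certain quadratic form on spinors is nonnegative. We evaluate it on
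\[
\phi+c(\na u)\phi,\qquad \Delta u=h_0-h .
\]
If $A_0\geq0$ and $h>\ka_n-h_0$, the value is nonpositive, and this forces $h=h_0$ (Section \ref{sec:test}).

To obtain the lower bound on $h$, we use a parabolic equation on the fixed manifold $(\Si,\gamma)$. It preserves the condition $\la(h)\geq1$, loses arbitrarily little of $\int h$, and raises $h$ almost to
\[
h_*=\tfrac12\sqrt{\tfrac n{n-1}R}.
\]
The second inequality in \eqref{eq:pinch} says exactly that $h_*>\ka_n-h_0$. This settles case (a) of Definition \ref{df:ref}. Case (b) is reduced to case (a) by running the Shi--Tam equation on $\Si$ for a finite time.

\subsection{The regularized Jang equation}\label{sec:jang}

For a function $f$ on $\Om$, put
\[
W=\sqrt{1+|\na f|^2},\quad v=\frac{\na f}W,\quad b=\frac{\na^2f}W,\quad \bg=g+df\otimes df,\quad \bg(X,\cdot)=(b-k)(v,\cdot).
\]
Since $H>|P|$, the Dirichlet problem
\begin{equation}\label{eq:jang}
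\tr_\bg(b-k)=\tau f,\qquad f|_{\pa\Om}=0,
\end{equation}
has a smooth solution for all small $\tau>0$, in every dimension. See \cite{SY}, \cite[Lemma 2.2]{Ei} and \cite[Proposition 2.1]{Ch1}.

The function $W$ is bounded on $\pa\Om$ independently of $\tau$. Indeed, let $d$ be the distance to $\pa\Om$, and let $\zeta=-\log(1-d/d_0)$ on $\{d<d_0\}$. For $f=\pm\zeta$, the left side of \eqref{eq:jang} is $\mp H-P+O(d_0)$. If $d_0$ is small, the maximum principle gives $|f|\leq\zeta$ for the solution.

The Schoen--Yau identity \cite{SY}, in the form of \cite[Identity 9]{BK}, reads
\begin{equation}\label{eq:sy}
\begin{split}
R_\bg={}&2(\mu-J(v))+|b-k|_\bg^2+2|X|_\bg^2-2\di_\bg X\\
&+2\tau v(f)+\tau f(\tau f+2\tr_gk).
\end{split}
\end{equation}
For small $\delta>0$ we choose
\[
\tau=\frac{\delta^3}{1+2\sup|\tr_gk|},\qquad \Phi=\delta(1+\delta^2f^2)^{1/4}.
\]
We have $v(f)\geq0$, $\Phi^2\geq\delta^3|f|$ and $|df|_\bg\leq1$. With $q=|b-k|_\bg^2$, it follows that
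\begin{equation}\label{eq:int}
R_\bg\geq q+2|X|_\bg^2-2\di_\bg X-\Phi^2,\qquad |d\Phi|_\bg\leq\tfrac12\Phi^2 .
\end{equation}

On $\pa\Om$ the metrics $\bg$ and $g$ induce the same metric, and $\na f=s\nu$ for some function $s$. The normal and the mean curvature for $\bg$ are $\bar\nu=\nu/W$ and $\bar H=H/W$. By \eqref{eq:jang},
\[
\bg(X,\bar\nu)=s\,(b-k)(\bar\nu,\bar\nu)=-s\,(sH/W-P).
\]
Hence $\bar H-\bg(X,\bar\nu)=WH-sP\geq\sqrt{H^2-P^2}$. With $h=|\vH|/2$, we have shown that
\begin{equation}\label{eq:bdy}
\bar H-\bg(X,\bar\nu)\geq2h,\qquad \Phi=\delta\qquad\text{on }\pa\Om .
\end{equation}

\subsection{Dirac spinors on the Jang graph}\label{sec:dirac}

\begin{lm}\label{lm:witten}
Let $(\Om,\bg)$ be a compact connected spin manifold. Suppose that \eqref{eq:int} and \eqref{eq:bdy} hold for some $X$, $q\geq0$, $\Phi>0$ and $h>\delta>0$. Let $\chi$ be a smooth spinor on $\pa\Om$ with $\Pi_-\chi=\chi$. Then there is a smooth spinor $\psi$ on $\Om$, with $\Pi_-\psi=\chi$ on $\pa\Om$, such that
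\begin{equation}\label{eq:est}
\begin{split}
\int_\Om\Big(\frac12|\bar\na\psi|^2+\frac q4|\psi|^2\Big)
&+\int_{\pa\Om}(h-\delta)\Big|\Pi_+\psi-\frac{D\chi}{h-\delta}\Big|^2\\
&\leq\int_{\pa\Om}\Big(\frac{|D\chi|^2}{h-\delta}-(h-\delta)|\chi|^2\Big).
\end{split}
\end{equation}
The same holds with $\Pi_+$ and $\Pi_-$ exchanged.
\end{lm}

\begin{proof}
Everything in this proof refers to $\bg$, and $\bar D$ is its Dirac operator. Suppose that $\bar D\psi=\pm i\Phi\psi$. The real one-form $Z(Y)=\inn{iY\cdot\psi}{\psi}$ satisfies
\[
|Z|\leq|\psi|^2,\qquad \di Z=\mp2\Phi|\psi|^2,\qquad Z(\bar\nu)=|\Pi_+\psi|^2-|\Pi_-\psi|^2 .
\]
By the divergence theorem, $\psi=0$ if $\Pi_\mp\psi=0$ on $\pa\Om$. The two problems $(\bar D-i\Phi,\Pi_-)$ and $(\bar D+i\Phi,\Pi_+)$ are elliptic and adjoint to each other \cite{BB}. Both are injective, so both are solvable for all smooth data. Let $\bar D\psi=i\Phi\psi$ with $\Pi_-\psi=\chi$. The other case is treated in the same way, with the opposite sign.

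Integrating $\di(\Phi Z)$ and using $|d\Phi|\leq\frac12\Phi^2$, we get
\begin{equation}\label{eq:phi}
\frac32\int_\Om\Phi^2|\psi|^2\leq\delta\int_{\pa\Om}|\psi|^2 .
\end{equation}
The integrated Lichnerowicz formula is
\[
\int_\Om\Big(|\bar\na\psi|^2+\frac{R_\bg}4|\psi|^2-\Phi^2|\psi|^2\Big)
=\int_{\pa\Om}\Big(\re\inn{D\psi}{\psi}-\frac{\bar H}2|\psi|^2\Big).
\]
Insert \eqref{eq:int}, integrate the term $\di X$ by parts, and use
\[
|\bar\na\psi|^2+\tfrac12X(|\psi|^2)+\tfrac12|X|^2|\psi|^2\geq\tfrac12|\bar\na\psi|^2 .
\]
The terms containing $\Phi$ add up to $-\frac54\Phi^2|\psi|^2$. So \eqref{eq:phi} and \eqref{eq:bdy} give
\[
\int_\Om\Big(\frac12|\bar\na\psi|^2+\frac q4|\psi|^2\Big)
\leq\int_{\pa\Om}\big(\re\inn{D\psi}{\psi}-(h-\delta)|\psi|^2\big).
\]
Since $D$ anticommutes with $\omega$, we have $\int\inn{D\psi}{\psi}=2\re\int\inn{D\chi}{\Pi_+\psi}$. Completing the square yields \eqref{eq:est}.
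\end{proof}

\begin{pro}\label{pro:lambda}
Under the hypotheses of Theorem \ref{thm:main}, $\la(|\vH|/2)\geq1$ on every component of $\pa\Om$.
\end{pro}

\begin{proof}
Let $\xi$ be a spinor on one component, extended by zero to the others. Apply Lemma \ref{lm:witten} to $\chi=\Pi_-\xi$ and to $\chi=\Pi_+\xi$, and let $\delta\to0$. The sum of the two inequalities is $\int h|\xi|^2\leq\int h^{-1}|D\xi|^2$.
\end{proof}

\subsection{A test spinor on the boundary}\label{sec:test}

In this subsection and the next two, all integrals are over $\Si$.

\begin{lm}\label{lm:gap}
Suppose that $\la(h)\geq1$ and $\la(h')\geq1$. For a smooth spinor $\psi$, put
\[
\alpha=\frac{(D+h')\psi}{h+h'},\qquad \beta=\frac{(D-h)\psi}{h+h'} .
\]
Then $\int(h+h')\re\inn{\alpha}{\beta}\geq0$. If equality holds, then $D\alpha=h\alpha$.
\end{lm}

\begin{proof}
The operator $D$ is invertible, and $D^{-1}h$ is self-adjoint on $L^2(h\,d\sigma)$ with norm at most one. The same is true for $h'$. Therefore
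\[
\int\inn{D^{-1}(h\alpha)}{h\alpha}\leq\int h|\alpha|^2,\qquad
-\int\inn{D^{-1}(h'\beta)}{h'\beta}\leq\int h'|\beta|^2 .
\]
Equality in the first of these implies $D\alpha=h\alpha$.

By definition, $\alpha-\beta=\psi$ and $h\alpha+h'\beta=D\psi$. Since $D^{-1}$ is self-adjoint, the sum of the two left sides is
\begin{align*}
\re\int\inn{D^{-1}(h\alpha+h'\beta)}{h\alpha-h'\beta}
&=\re\int\inn{\alpha-\beta}{h\alpha-h'\beta}\\
&=\int\big(h|\alpha|^2+h'|\beta|^2-(h+h')\re\inn{\alpha}{\beta}\big).
\end{align*}
Both assertions follow.
\end{proof}

\begin{pro}\label{pro:test}
Suppose that \eqref{eq:killing} holds on the closed connected manifold $\Si$, with $A_0\geq0$, $\ka_n<H_0$ and $\la(h_0)=1$. If $\la(h)\geq1$ and $h>\ka_n-h_0$, then $\int h\leq\int h_0$. Equality holds only if $h=h_0$.
\end{pro}

\begin{proof}
Assume first that $\int h=\int h_0$. Solve $\Delta u=h_0-h$, and put $\psi=\phi+c(\na u)\phi$. By \eqref{eq:killing} and the Clifford relations,
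\begin{align*}
D\big(c(\na u)\phi\big)&=-(\Delta u)\phi-c(\na u)D\phi-2\na_{\na u}\phi\\
&=(h-h_0)\phi+c\big((A_0-h_0)\na u\big)\phi .
\end{align*}
Thus
\begin{align*}
(D+h_0)\psi&=(h+h_0)\phi+c(A_0\na u)\phi,\\
(D-h)\psi&=-c\big((h+h_0-A_0)\na u\big)\phi .
\end{align*}
We have $\re\inn{c(Y)\phi}{\phi}=0$ and $\re\inn{c(Y)\phi}{c(Y')\phi}=\inn{Y}{Y'}$. So Lemma \ref{lm:gap}, with $h'=h_0$, gives
\[
\int\frac{\inn{A_0\na u}{(h+h_0-A_0)\na u}}{h+h_0}\leq0 .
\]
On the other hand, $A_0\geq0$ and $h+h_0-A_0>0$, and these operators commute. Hence the integrand is nonnegative. It follows that equality holds and that $A_0\na u=0$. Then $\alpha=\phi$, and the equality case of Lemma \ref{lm:gap} gives $D\phi=h\phi$. So $h=h_0$.

Now suppose that $\int h>\int h_0$. Since $\ka_n-h_0<h_0$, there is a smooth function $\ell$ with
\[
\max(\ka_n-h_0,0)<\ell<\min(h,h_0).
\]
For some $\theta\in(0,1)$, the function $h_1=\theta h+(1-\theta)\ell$ has the same integral as $h_0$. As $h_1<h$, formula \eqref{eq:ray} gives $\la(h_1)>1$. By the first part of the proof, $h_1=h_0$. This contradicts $\la(h_0)=1$.
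\end{proof}

\subsection{Two flows that preserve the eigenvalue bound}\label{sec:flow}

We need the variation of $\la$ when both $\gamma$ and $h$ change.

\begin{lm}\label{lm:var}
Let $\gamma_t$ and $h_t>0$ be smooth families with
\begin{equation}\label{eq:flow}
\dot\gamma=2wB,\qquad \dot h=-\tfrac12\Delta w+w\big(\tfrac14R-Q\big),
\end{equation}
where $w>0$ and $Q$ are functions and $B$ is a symmetric tensor. Then $\la=\la(h_t)$, computed with $\gamma_t$, is locally Lipschitz in $t$. Suppose that $\la$ is positive and differentiable at $t$, and let $D\psi=\la h\psi$ with $\int h|\psi|^2=1$. Then
\begin{equation}\label{eq:var}
\dot\la\geq\int w\Big(\la|\na\psi|^2-|B||\na\psi||\psi|+\la(Q-\la^2h^2)|\psi|^2\Big).
\end{equation}
\end{lm}

\begin{proof}
Identify the spinor bundles of the metrics $\gamma_t$ isometrically, as in Bourguignon and Gauduchon \cite{BG}. Their variation formula is
\[
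\dot D=-w\sum_ic(Be_i)\na_{e_i}+c(Y)
\]
for a real vector field $Y$. The Lipschitz property follows from \eqref{eq:ray} and the elliptic estimate for $D$.

Keep $\psi$ fixed. Its quotient in \eqref{eq:ray} is at least $\la^2$ at all times, and equals $\la^2$ at the given time. So the two have the same derivative there. The variation of the area form cancels, because $h^{-1}|D\psi|^2=\la^2h|\psi|^2$ pointwise. We obtain
\[
\dot\la=\int\big(\re\inn{\dot D\psi}{\psi}-\la\dot h|\psi|^2\big).
\]
The first term of the integrand is at least $-w|B||\na\psi||\psi|$. For the second, note that $\re\inn{D^2\psi}{\psi}=\la^2h^2|\psi|^2$. The Lichnerowicz formula on $\Si$ therefore gives
\[
\tfrac12\Delta|\psi|^2=|\na\psi|^2+\big(\tfrac14R-\la^2h^2\big)|\psi|^2 .
\]
Integrating $\Delta w$ by parts proves \eqref{eq:var}.
\end{proof}

The first flow keeps the metric fixed. Its threshold $h_*$ is the one in Friedrich's eigenvalue estimate \cite{Fr}. Related deformations of the mean curvature of a filling, by the quasi-spherical equation, are studied by Wang and Wei \cite{WW}.

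\begin{lm}\label{lm:raise}
Suppose that $R>0$ and $\la(h)\geq1$.
\begin{enumerate}
\item[(i)] For each $\ep\in(0,1)$ there is a smooth $\tilde h\geq(1-\ep)h_*$ with $\la(\tilde h)\geq1$ and $\int\tilde h\geq\int h-\ep$.
\item[(ii)] If $h<h_*$ somewhere, there is a smooth $\tilde h>0$ with $\la(\tilde h)\geq1$ and $\int\tilde h>\int h$.
\end{enumerate}
\end{lm}

\begin{proof}
For $p>2$, consider \eqref{eq:flow} with initial value $h$ and
\[
B=0,\qquad w=(h_*/h)^p,\qquad Q=\tfrac{n-1}nh^2 .
\]
Since $\frac14R=\frac{n-1}nh_*^2$, the equation can be written as
\[
\frac{h_*}{p}\,w^{-1-1/p}\,\dot w=\frac12\Delta w-\frac R4\big(w-w^{1-2/p}\big).
\]
Constants $\geq1$ are supersolutions, and positive constants $\leq1$ are subsolutions. So $w$ stays between two positive constants, and the equation is uniformly parabolic. By the Krylov--Safonov and Schauder estimates, it has a smooth solution for all $t\geq0$.

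The inequality $|\na\psi|^2\geq\frac1n|D\psi|^2$ and \eqref{eq:var} give
\[
\dot\la\geq\frac{n-1}n\,\la(1-\la^2)\int wh^2|\psi|^2 .
\]
This is nonnegative whenever $0<\la\leq1$. Hence $\la\geq1$ for all $t$.

By Young's inequality, $w^{1-2/p}\leq w+2/p$. Therefore
\begin{equation}\label{eq:mass}
\frac d{dt}\int h=\int\frac R4\big(w-w^{1-2/p}\big)\geq-\frac1{2p}\int R .
\end{equation}
Let $\theta(t)=\min_\Si h/h_*$. At a point where this minimum is attained, $w$ has a maximum, so $\Delta w\leq0$. At almost every time with $\theta\leq1-\ep$, it follows that
\[
\dot\theta\geq\tfrac{n-1}n(\min h_*)\,\theta^{-p}(1-\theta^2)\geq\tfrac12(\min h_*)\,\ep\,(1-\ep)^{-p}.
\]
For large $p$ the right side exceeds one, so $\theta(1)\geq1-\ep$. Together with \eqref{eq:mass}, this proves (i) with $\tilde h=h_1$.

If $h<h_*$ somewhere, then at $t=0$ the integrand in \eqref{eq:mass} tends to $+\infty$ on an open set as $p\to\infty$, and it is uniformly bounded below. So $\int h$ increases initially when $p$ is large. This proves (ii).
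\end{proof}

The second flow is the equation of \cite{ST,EMW}, and the monotonicity formula below is theirs. What we add is that it preserves the eigenvalue bound.

\begin{lm}\label{lm:out}
Let $\Si_t$, $0\leq t\leq1$, be the leaves in Definition \ref{df:ref}(b). Let $h$ be a function on $\Si_0$ with $\la(h)\geq1$. Then $h$ extends to a smooth positive function on all the leaves, such that $\la(h)\geq1$ on each of them and
\begin{equation}\label{eq:mono}
\frac d{dt}\int_{\Si_t}(h-h_0)=\frac14\int_{\Si_t}\eta R\,\frac{(h-h_0)^2}{hh_0}.
\end{equation}
Here $\eta>0$ is the normal speed of the leaves.
\end{lm}

\begin{proof}
Identify the leaves along their orthogonal trajectories. Then
\[
\dot\gamma=2\eta A_0,\qquad \dot H_0=-\Delta\eta-|A_0|^2\eta,\qquad \pa_t\,d\sigma=\eta H_0\,d\sigma .
\]
Consider \eqref{eq:flow} with
\[
w=\eta h_0/h,\qquad B=(h/h_0)A_0,\qquad Q=h^2+\tfrac14|B|^2 .
\]
The equation for $\gamma$ holds automatically. The equation for $h$ becomes
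\[
\eta h_0\dot w=\tfrac12w^2\Delta w-\tfrac14Rw^3+\Big(\pa_t(\eta h_0)+\tfrac14\eta^2\big(H_0^2+|A_0|^2\big)\Big)w .
\]
As $R>0$, the maximum principle bounds $w$ from above on $[0,1]$, and then from below by a positive constant. So there is a smooth solution on $[0,1]$, as before.

Using $4h^2-|B|^2=(h/h_0)^2R$, we find
\[
\frac d{dt}\int h=\int\frac w4\big(R+4h^2-|B|^2\big)=\frac14\int\eta R\Big(\frac{h_0}h+\frac h{h_0}\Big).
\]
Also $\frac d{dt}\int h_0=\frac12\int\eta R$. This proves \eqref{eq:mono}.

In \eqref{eq:var}, use $|B||\na\psi||\psi|\leq\la|\na\psi|^2+\frac1{4\la}|B|^2|\psi|^2$. The result is
\[
\dot\la\geq\frac{1-\la^2}{\la}\int wh^2\Big(\la^2-\frac{|A_0|^2}{H_0^2}\Big)|\psi|^2 .
\]
Since $R>0$, the ratio $|A_0|/H_0$ is bounded on all the leaves by a constant $\theta<1$. So $\dot\la\geq0$ whenever $\theta\leq\la\leq1$, and $\la$ cannot fall below one.
\end{proof}

\subsection{Proof of Theorem \ref{thm:spec}}

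The case $\la(h)=0$ is trivial. Otherwise we rescale $h$ so that $\la(h)=1$. Since $\la(h_0)=1$, it suffices to prove the following claim: if $\la(h)\geq1$, then $\int h\leq\int h_0$, with equality only for $h=h_0$.

In case (a), \eqref{eq:pinch} gives $(1-\ep)h_*>\ka_n-h_0$ for all small $\ep$. Proposition \ref{pro:test} therefore applies to the function $\tilde h$ of Lemma \ref{lm:raise}(i). It gives $\int h-\ep\leq\int h_0$, and we let $\ep\to0$.

If $\int h=\int h_0$, then Lemma \ref{lm:raise}(ii) and the inequality just proved show that $h\geq h_*$. Proposition \ref{pro:test} now applies to $h$ itself, and gives $h=h_0$.

In case (b), extend $h$ by Lemma \ref{lm:out}. By \eqref{eq:mono} and case (a),
\[
\int_{\Si_0}(h-h_0)\leq\int_{\Si_1}(h-h_0)\leq0 .
\]
If the left side is zero, then \eqref{eq:mono} forces $h=h_0$. \qed

\subsection{Positivity and the case of equality}

Proposition \ref{pro:lambda} and Theorem \ref{thm:spec} give $E(\Si)\geq0$. They also show that $E(\Si)=0$ only if $|\vH|=H_0$ on $\Si$. We assume this from now on and identify $\Om$ in three steps. For connected boundary, the conclusions of the first two steps can also be obtained from \cite[Theorem 1.3]{Ch2}.

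\medskip
\noindent\emph{Step 1: the Jang graphs converge.} Apply Lemma \ref{lm:witten} on the Jang graphs, with $\chi=\Pi_-\phi$ on $\Si$ and $\chi=0$ on the other components. Then $D\chi=h_0\Pi_+\phi$, and
\[
\int_\Si h_0\big(|\Pi_+\phi|^2-|\Pi_-\phi|^2\big)=\re\int_\Si\inn{D\phi}{\omega\phi}=0 .
\]
So the right side of \eqref{eq:est} tends to zero with $\delta$. Hence $\psi_\delta\to\phi$ in $L^2(\Si)$. Since the volume form of $\bg$ dominates that of $g$, we also have
\[
e_\delta:=|\bar\na\psi_\delta|_\bg+|\psi_\delta|\,|b-k|_\bg\to0\quad\text{in }L^2(\Om,g).
\]

Put $\rho_\delta=W^{-2}\min(|\psi_\delta|,1)$. For covariant $j$-tensors, $|\cdot|_g\leq W^j|\cdot|_\bg$. Also $d\log W=b(v,\cdot)$. Therefore
\[
|d\rho_\delta|_g\leq2|k|_g\,\rho_\delta+2e_\delta .
\]
Along a subsequence, $\rho_\delta$ converges weakly in $W^{1,2}$ and almost everywhere to a function $\rho$ with $|d\rho|\leq C\rho$. The trace of $\rho$ on $\Si$ is positive, because $W$ is uniformly bounded there. The functions $\log(\rho+\ep)$ are uniformly Lipschitz, so $\rho$ is bounded below by a positive constant.

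On $\bR\oplus T\Om$, consider the connection
\[
\na^k_Y(a,V)=\big(Ya-k(Y,V),\ \na_YV-a\,k(Y)\big)
\]
and the section $T_\delta=(W,\na f)$. We have $|\na^kT_\delta|_g\leq2W^3|b-k|_\bg$, so $\rho_\delta^2|\na^kT_\delta|_g\leq2e_\delta$. Moreover $\rho_\delta T_\delta$ is uniformly bounded. Hence $\rho_\delta^2T_\delta$ is bounded in $W^{1,2}$, and along a further subsequence $T_\delta$ converges almost everywhere to a section $T$.

We can now pass to the weak limit in
\[
\na^k(\rho_\delta^2T_\delta)-2\,d\rho_\delta\otimes\rho_\delta T_\delta=\rho_\delta^2\,\na^kT_\delta .
\]
The result is $\na^kT=0$. Thus $T=(a,V)$ is smooth, with $a=\sqrt{1+|V|^2}$ and $\na V=ak$. The one-form $V^\flat$ is closed, and its pullback to $\pa\Om$ vanishes.

\medskip
\noindent\emph{Step 2: the limit has a parallel spinor.} Let $\bg=g+V^\flat\otimes V^\flat$. Locally this is the metric of a Jang graph with $b=k$ and $\tau=0$. By \eqref{eq:sy} and \eqref{eq:bdy}, $R_\bg\geq0$ and $\bar H\geq|\vH|$.

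Apply Lemma \ref{lm:witten} to this fixed metric, with $X=0$, $q=0$, $\Phi\equiv\delta$ and the same $\chi$. Then $\bar\na\psi_\delta\to0$ in $L^2$, and the boundary values tend to $\phi$ on $\Si$ and to zero elsewhere. By the Poincar\'e inequality, $\psi_\delta$ converges to a parallel spinor with these boundary values. Its length is constant, so $\pa\Om=\Si$. The metric $\bg$ is Ricci-flat, and \eqref{eq:gauss} and \eqref{eq:killing} show that its boundary has shape operator $A_0$.

Since $\bg$ is Ricci-flat and $\bar H>0$, the Bochner formula gives $H^1(\Om,\pa\Om;\bR)=0$. So $V=\na f$ for a function $f$ that vanishes on $\Si$. The graph of $f$ in $(\bR\times\Om,-dt^2+\bg)$ has induced metric $g$ and second fundamental form $b=k$.

\medskip
\noindent\emph{Step 3: $(\Om,\bg)$ is isometric to $M_0$.} Two Ricci-flat metrics with the same first and second fundamental forms on the boundary are isometric near it \cite{AH,Bi}. Let $d$ and $d_0$ now denote the distances to the boundary in $(\Om,\bg)$ and in $M_0$. Let $I$ be such an isometry between the collars of width $2\ep$. We take $\ep$ so small that the level sets in these collars are smooth and have positive mean curvature.

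Consider the space of germs of isometries from the interior of $\Om$ to the interior of $M_0$. Let $\mathcal G$ be the connected component containing the germs of $I$. It is a Riemannian manifold with local isometries $\pi$ and $\pi_0$ to $\Om$ and $M_0$. The germs of $I$ at points with $d\leq\ep$ form a component $N_0$ of the closed set
\[
N=\{d\circ\pi\leq\ep\}\cup\{d_0\circ\pi_0\leq\ep\}.
\]
Ricci-flat metrics are analytic, so each germ outside $N$ extends to a ball of a fixed radius. Hence the closure of $\mathcal G\setminus N$ is complete.

If $N\neq N_0$, there is a shortest geodesic from the compact set $\pa N_0$ to $N\setminus N_0$. It meets two hypersurfaces orthogonally, and each has positive mean curvature for the normal pointing away from the geodesic. This contradicts the second variation formula in a Ricci-flat manifold. So $N=N_0$.

It follows that $\pi$ and $\pi_0$ map the closure of $\mathcal G\setminus N$ onto $\{d\geq\ep\}$ and $\{d_0\geq\ep\}$ as coverings. They have one sheet over the boundary, so they are isometries. Thus $I$ extends to an isometry from $(\Om,\bg)$ to $M_0$.

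\medskip
Conversely, for a graph as in Theorem \ref{thm:main} we have $\bg=g_0$ and $b=k$. In the notation of Section \ref{sec:jang}, $P=sH/W$, so $|\vH|=H/W=H_0$. This completes the proof of Theorem \ref{thm:main}. \qed

\subsection{Schoen's question and two variants}

Let $n=2$, and let $\Si$ have positive Gauss curvature. The proof of $E(\Si)\geq0$ then uses only equations on $\Om$ and on $\Si$. The metrics in Lemma \ref{lm:out} are $\gamma((1+tA_0)\,\cdot\,,(1+tA_0)\,\cdot\,)$ for $t$ in a bounded interval, and they are determined by $\gamma$. If $\ka_2<(3+2\sqrt2)\ka_1$, even that lemma is not needed.

The argument also covers the Wang--Yau energy for an admissible time function. Wang and Yau \cite{WY} bound this energy from below by a positive multiple of $\int(H_0-2h)$, taken over the boundary of a Jang graph. That boundary has positive Gauss curvature, $2h=\bar H-\bg(X,\bar\nu)$ is positive, and $R_\bg\geq2|X|^2-2\di X$. Lemma \ref{lm:witten} with constant $\Phi$ gives $\la(h)\geq1$, and Theorem \ref{thm:spec} shows that the integral is nonnegative. This answers Schoen's question, as stated in \cite{MY}, for the Brown--York, Liu--Yau and Wang--Yau masses.

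We end with two variants of Theorem \ref{thm:main}. First, conditions (a) and (b) can be replaced by the assumptions that $\pa M_0$ is convex with $R>0$ and that $|\vH|>2\ka_n-H_0$. Proposition \ref{pro:test} then applies directly. The last assumption holds whenever $|\vH|$ is close to $H_0$.

Second, $E(\Si)\geq0$ remains true if $\Om$ is complete and noncompact with boundary $\Si$. In that case the inequality $\la(|\vH|/2)\geq1$ is \cite[Theorem 1.3]{Ch2}, and Theorem \ref{thm:spec} applies as before.

\begin{thebibliography}{EMW}

\bibitem[AH]{AH} M. T. Anderson and M. Herzlich, \emph{Unique continuation results for Ricci curvature and applications}, J. Geom. Phys. 58 (2008); erratum, 60 (2010).

\bibitem[Ba]{Ba2} C. B\"ar, \emph{Upper bound for the total mean curvature of spin fill-ins}, arXiv:2601.06713.

\bibitem[BB]{BB} C. B\"ar and W. Ballmann, \emph{Boundary value problems for elliptic differential operators of first order}, Surv. Differ. Geom. 17 (2012).

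\bibitem[Bi]{Bi} O. Biquard, \emph{Continuation unique \`a partir de l'infini conforme pour les m\'etriques d'Einstein}, Math. Res. Lett. 15 (2008).

\bibitem[BG]{BG} J.-P. Bourguignon and P. Gauduchon, \emph{Spineurs, op\'erateurs de Dirac et variations de m\'etriques}, Comm. Math. Phys. 144 (1992).

\bibitem[BK]{BK} H. L. Bray and M. A. Khuri, \emph{P.D.E.'s which imply the Penrose conjecture}, Asian J. Math. 15 (2011).

\bibitem[BY]{BY} J. D. Brown and J. W. York, \emph{Quasilocal energy and conserved charges derived from the gravitational action}, Phys. Rev. D 47 (1993).

\bibitem[Ch1]{Ch1} T.-K. A. Chow, \emph{Quasilocal mass and rigidity for spin initial data sets}, arXiv:2612.15231.

\bibitem[Ch2]{Ch2} T.-K. A. Chow, \emph{Total mean curvature and rigidity for complete spin initial data sets}, arXiv:2612.19023.

\bibitem[Da]{Da} X. Dai, \emph{A positive mass theorem for spaces with asymptotic SUSY compactification}, Comm. Math. Phys. 244 (2004).

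\bibitem[Do]{Do} S. K. Donaldson, \emph{Calabi--Yau metrics on Kummer surfaces as a gluing problem}, in Advances in Geometric Analysis, International Press, 2012.

\bibitem[Ei]{Ei} M. Eichmair, \emph{The Plateau problem for marginally outer trapped surfaces}, J. Differential Geom. 83 (2009).

\bibitem[EMW]{EMW} M. Eichmair, P. Miao and X. Wang, \emph{Extension of a theorem of Shi and Tam}, Calc. Var. Partial Differential Equations 43 (2012).

\bibitem[FHH]{FHH} G. Frenck, B. Hanke and S. Hirsch, \emph{Surgery and total mean curvature}, arXiv:2601.10617.

\bibitem[Fr]{Fr} T. Friedrich, \emph{Der erste Eigenwert des Dirac-Operators einer kompakten Riemannschen Mannigfaltigkeit nichtnegativer Skalarkr\"ummung}, Math. Nachr. 97 (1980).

\bibitem[HM]{HM} O. Hijazi and S. Montiel, \emph{A holographic principle for the existence of parallel spinor fields and an inequality of Shi--Tam type}, Asian J. Math. 18 (2014).

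\bibitem[HMR]{HMR} O. Hijazi, S. Montiel and S. Raulot, \emph{On a Liu--Yau type inequality for surfaces}, Pacific J. Math. 272 (2014).

\bibitem[LY]{LY} C.-C. M. Liu and S.-T. Yau, \emph{Positivity of quasi-local mass II}, J. Amer. Math. Soc. 19 (2006).

\bibitem[MM]{MM} C. Mantoulidis and P. Miao, \emph{Total mean curvature, scalar curvature, and a variational analog of Brown--York mass}, Comm. Math. Phys. 352 (2017).

\bibitem[MY]{MY} P. Mondal and S.-T. Yau, \emph{Compact proof of the positivity of quasi-local masses for a class of initial data}, arXiv:2609.17361.

\bibitem[SY]{SY} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem II}, Comm. Math. Phys. 79 (1981).

\bibitem[ST]{ST} Y. Shi and L.-F. Tam, \emph{Positive mass theorem and the boundary behaviors of compact manifolds with nonnegative scalar curvature}, J. Differential Geom. 62 (2002).

\bibitem[WY]{WY} M.-T. Wang and S.-T. Yau, \emph{Isometric embeddings into the Minkowski space and new quasi-local mass}, Comm. Math. Phys. 288 (2009).

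\bibitem[WW]{WW} W. Wang and G. Wei, \emph{Diffusion and reaction in the quasi-spherical equation: mean curvature deformations for fill-ins}, arXiv:2609.13999.

\end{thebibliography}

\end{document}
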